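# Sampling random arborescences in almost-linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We sample a random spanning arborescence of any weighted directed graph with $m$ edges, with inverse-polynomial error, in $m^{1+o(1)}$ arithmetic operations. The same bound follows for uniformly random directed Eulerian tours. The main tool is a data structure for an arbitrary Markov chain: after $m^{1+o(1)}$ preprocessing, it samples in $m^{o(1)}$ time the point at which a walk from any given state leaves a fixed set. We also compute the stationary distribution of any irreducible chain, with small relative error in every entry, in $m^{1+o(1)}$ operations. None of these bounds depends on the weights or on the mixing time.

## 1. Introduction

An *arborescence* rooted at $r$ contains one outgoing edge of every vertex other than $r$ and has no cycle. A *random arborescence* is chosen with probability proportional to the product of its edge weights. Random spanning trees of undirected graphs are the symmetric special case.

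### Previous results

For undirected graphs, Kelner and Mądry [KM09] obtained time $\tilde O(m\sqrt n)$ by *shortcutting* a random walk across regions it has already visited. Mądry, Straszak and Tarnawski [MST15] used the effective resistance metric to reach $\tilde O(m^{4/3})$, and Schild [Sch18] reached $m^{1+o(1)}$. Anari, Liu, Oveis Gharan, Vinzant and Vuong [ALOVV21] then obtained nearly linear time using a walk on matroid bases.

These results rely on reversibility or on matroid structure. For directed graphs the best bounds were the following.

* For general digraphs, matrix multiplication time $O(n^\omega)$ [CMN96], or a hitting time [Wil96], which can be exponential even without weights. Anari, Hu, Saberi and Schild [AHSS21] gave a parallel algorithm with polynomial work and noted that no almost-linear algorithm was known.
* For unweighted Eulerian digraphs, $\tilde O(m^{3/2})$, by Anari's recent sampler for Eulerian tours [Ana26].

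To my knowledge, no subquadratic bound was known for general sparse digraphs.

### New results

Write $O^*(f)$ for $f\cdot 2^{O(\sqrt{\log m\log\log m})}$, and fix any constant $\kappa>0$.

**Theorem A.** Let a digraph have $m$ edges with arbitrary positive weights, and a root reachable from every vertex. In expected time $O^*(m)$ one can sample a random arborescence, up to total variation error $m^{-\kappa}$. The same holds for a uniformly random Eulerian tour of a connected Eulerian directed multigraph with $m$ edges.

**Theorem B.** Let a Markov chain have $m$ transitions, and let $S$ be a set that the walk leaves almost surely. With high probability, $O^*(m)$ preprocessing yields a data structure that, given any $v\in S$, samples the transition by which the walk from $v$ first leaves $S$. A query takes time $O^*(1)$ and has total variation error at most $m^{-\kappa}$.

This operation is the bottleneck of the shortcutting approach. Even for undirected graphs, the implementations in [KM09, MST15, Sch18] use a linear solve per boundary edge, or linear solves for every query.

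**Theorem C.** The stationary distribution of an irreducible chain with $m$ transitions can be computed within a factor $1\pm m^{-\kappa}$ in every entry, in time $O^*(m)$ with high probability. The same holds for $(I-P)^{-1}b$ and $b^\top(I-P)^{-1}$, where $b\ge0$ and $P$ is any transient substochastic matrix of size $m$.

Directed Laplacian solvers [CKP+16, CKK+18] have running time polynomial in the logarithm of a condition number, and that logarithm can be of order $n$. Almost-linear entrywise approximation was known for symmetric diagonally dominant M-matrices [FGY25], there with a bit-complexity bound.

**Model.** Time counts unit-cost operations on real numbers: arithmetic, comparison, elementary functions, rounding to a power of two, and drawing a uniform variable. I do not give a bit-complexity analysis.

### Outline

As a walk runs, the conditional law of its endpoint is a martingale with entropy $O(\log n)$. It therefore changes noticeably only polylogarithmically many times. We cluster states by this law, so that the walk changes cluster rarely. Small clusters are handled recursively. There are few large clusters, so their contribution has low rank.

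Section 3 turns this idea into a shallow representation of the Green's function. Sections 4 and 5 derive Theorems B and C. Section 6 proves Theorem A by shortcutting across balls in a directed resistance metric, in the spirit of [MST15, Sch18].

## 2. Preliminaries

Throughout, $m$ is the size of the original input and is assumed large. The notations $\tilde O$, $O^*$ and "with high probability" always refer to this $m$, including in recursive calls. We condition on the success of all high-probability subroutines. A quantity is *moderate* if it is at most $2^{\operatorname{polylog}m}$. A *tiny* parameter is one whose reciprocal may be any moderate quantity we choose.

A *transient chain* is a substochastic matrix $P$ on a set $V$ of $n$ states whose Green's function $G=\sum_{t\ge0}P^t$ is finite. A step from $v$ kills the walk with probability $q(v)=1-\sum_uP(v,u)$. Let $\operatorname{vol}(v)$ be one plus the number of nonzero entries in row $v$. The *size* of $P$ is $\mu=\operatorname{vol}(V)$, which will always be $\tilde O(m)$.

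The norm $\|\cdot\|$ of a matrix is its maximum absolute row sum. We call $\|G\|$ the *lifetime*. We write $P_S$ for the principal submatrix on $S$ and $G_S$ for its Green's function.

We use the following known results.

**Fact 1** [CKP+16, CKK+18]. If the lifetime is moderate and $\delta$ is tiny, then $Gb$ and $G^\top b$ can be computed with additive error $\delta\|b\|_\infty$ in time $\tilde O(\mu)$, with high probability.

To apply those solvers, delete sufficiently small entries of $P$ and scale it by $1-\delta'$ for a tiny $\delta'$. This changes $G$ negligibly and makes $I-P$ strictly diagonally dominant. Checking residuals amplifies the success probability.

**Fact 2** (matrix-tree theorem [Cha82]). Each entry of $G$ is a ratio of polynomials with nonnegative coefficients and degree at most $n$ in the off-diagonal entries of $P$ and the entries of $q$. Changing these by factors $e^{\pm\varepsilon}$ therefore changes $G$ entrywise by factors $e^{\pm2n\varepsilon}$.

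**Fact 3** [Ald90, Bro89]. In a connected Eulerian weighted digraph, the first-entrance edges of a random walk from $r$ form a spanning tree directed away from $r$. Its probability is proportional to the product of its edge weights.

**Fact 4** [Bar96]. For any $\sigma>0$, an $n$-point metric space has a random partition into parts of diameter less than $\sigma$ such that each ball of radius $\sigma/O(\log n)$ lies in one part with probability at least $1/2$.

### Covers

A *cover* of $V$ is a partition into *cells*, together with a *region* containing each cell, such that the regions have total cardinality at most $30|V|$ and total volume at most $30\operatorname{vol}(V)$.

**Lemma 1.** There is $\beta=O(\log^{3/2}m)$ with the following property. Given points $z_v\in\mathbb R^d$ and $\Delta>0$, in time $\tilde O(nd)$ we can find a cover in which every region has diameter at most $\Delta$ and contains all points within $\Delta/\beta$ of its cell. Coincident points lie in the same regions.

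*Proof.* Use a Johnson–Lindenstrauss projection to $d'=O(\log m)$ dimensions that multiplies distances by factors in $[1,2]$. The cells are the nonempty cubes of a randomly shifted grid of side $a=\Delta/(3\sqrt{d'})$. To form a region, enlarge the cube by $a/d'$ on every side. The distance properties hold with $\beta=6d'^{3/2}$.

A point lies in $(1+2/d')^{d'}\le e^2$ enlarged cubes in expectation. By Markov's inequality, both size bounds hold with probability at least $1/2$. They can be checked before listing the regions, and we repeat until they hold. ∎

**Lemma 2.** There is $\eta=1/\operatorname{polylog}m$ with the following property. Let $K$ be a substochastic matrix with rows $K_v$. Using $\tilde O(1)$ products of $K$ with vectors, each with tiny error, and $\tilde O(n)$ further time, we can find a cover such that:

* any two rows in a region are within $\ell_1$ distance $1/16$;
* if $\|K_u-K_v\|_1\le\eta$, then $u$ is in the region of the cell of $v$.

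*Proof.* We combine Cauchy sketches [Ind06] with random Fourier features [RR07]. Put $\eta=1/(27\beta^2)$. Draw $d=O(\eta^{-2}\log m)$ vectors $g_l$ of independent standard Cauchy variables, and set
$$z_v=d^{-1/2}\big(e^{\mathrm i(Kg_l)(v)}\big)_{l\le d}.$$
Then $\mathbb E\|z_u-z_v\|_2^2=2-2e^{-\|K_u-K_v\|_1}$. By Hoeffding's inequality, all squared distances are within $\eta/2$ of their means. The $g_l$ are polynomially bounded with high probability, so computational errors add less than $\eta/2$.

Rows at distance at most $\eta$ thus give squared distance at most $3\eta$. Rows at distance more than $1/16$ give squared distance more than $1/9$. Apply Lemma 1 with $\Delta=1/3$. ∎

## 3. A shallow network for the Green's function

A *network* is an acyclic digraph with arc weights $W(a,b)\ge0$, in which each node $a$ has a label $\bar a\in V$. Each state $v$ has an input node $v^{\rm in}$ with no incoming arcs and an output node $v^{\rm out}$ with no outgoing arcs, both labelled $v$.

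The arcs are partitioned into *blocks*. A block consists of all arcs from a node set $I$ to a node set $I'$, and has size $|I|+|I'|$. An ordinary arc is a $1\times1$ block. The *size* of the network is the number of nodes plus the sizes of all blocks. Its *depth* is the length of its longest path. Let $W^*=\sum_{t\ge0}W^t$ be the matrix of total path weights.

**Theorem 3.** Let $P$ have size $\mu$ and lifetime at most $T$, where $T$ is moderate, and let $\delta$ be tiny. In time $O^*(\mu)$ we can construct a network of size $O^*(\mu)$ and depth $O^*(1)$ such that:

* **(N1)** $W^*(u^{\rm in},v^{\rm out})=G(u,v)$ for all states $u,v$;
* **(N2)** $W^*(a,b)\le G(\bar a,\bar b)$ for all nodes $a,b$;
* **(N3)** for each block we know a factorization, of rank $O^*(1)$, of a matrix $\widetilde W$ satisfying $W\le\widetilde W\le W+\delta$ entrywise.

The exact weights $W$ are used only in the analysis.

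*Proof.* Let $k=2^{\lceil\sqrt{\log m\log\log m}\rceil}$. We recurse on $n$, keeping $k,T,\delta$ fixed. If $n\le k$, use a single block with weights $G$, approximated by $n$ solves.

For (N3), it always suffices to approximate a block within $\delta/2$. We then add $\delta/2$ to every entry, which increases the rank by at most one.

**Step 1: regions.** Let $J=\lceil\log_2(32T)\rceil$ and $\gamma_j=1/(1+2^j)$. We construct sets $V=V_0\supseteq\dots\supseteq V_J$ and, for each $v\in V_j$, a set $S_j(v)\subseteq V_j$ containing $v$. Start with $S_0(v)=\{v\}$.

Define the *$j$-walk* as follows. Outside $V_j$ it stops. At a state of $V_j$ it stops with probability $\gamma_j$, and otherwise takes a step of $P$. Let $K_j(v,u)$ be the probability that the $j$-walk from $v$ stops at $u$. Applying $K_j$ to a vector takes one solve.

For $j<J$, apply Lemma 2 to the rows of $K_j$ indexed by $V_j$. Call a cell *large* if its region has more than $n/k$ states. There are at most $30k$ large cells. Remove them from $V_j$ to obtain $V_{j+1}$. For $v\in V_{j+1}$, let $S_{j+1}(v)$ be the region of its cell, intersected with $V_{j+1}$.

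For each $j$, the distinct sets $S_j(v)$ have at most $n/k$ states each and total volume at most $30\mu$. Also, for $j\ge1$,
$$u\in V_j\setminus S_j(v)\quad\Longrightarrow\quad\|K_{j-1}(u,\cdot)-K_{j-1}(v,\cdot)\|_1>\eta.\tag{1}$$
The *level* of $v$ is the largest $j$ with $v\in V_j$.

**Step 2: the walk changes region rarely.** Divide a $j$-walk into *legs*. A leg starting at $u$ lasts until the walk stops, dies, or steps out of $S_j(u)$. If it steps out to a state of $V_j$, a new leg starts there.

*Claim. From any start, the expected number of legs is at most $N_0=2+4\eta^{-2}\ln(n+1)$.*

For $j=0$, each leg stops immediately with probability $1/2$, which proves the claim.

For $j\ge1$, generate the walk as follows. Before each step, an alarm rings with probability $\gamma_{j-1}$. When it rings, the walk stops with probability $1/2$, and otherwise repeats the alarm test. The probability of stopping before the next step is $\gamma_{j-1}/(2-\gamma_{j-1})=\gamma_j$, as required.

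The alarms divide the walk into at most two *pieces* in expectation. Each piece is a $(j-1)$-walk, cut short if it leaves $V_j$.

Condition on the history at the start of a piece. Complete the piece to a full $(j-1)$-walk, using fresh randomness if necessary. Its outcome is a stopping state or death, so there are $n+1$ possibilities. Let $M_i$ be the conditional law of the outcome at the $i$-th time a leg starts during the piece. If there is no such time, let $M_i$ be the point mass at the outcome.

The sequence $(M_i)$ is a martingale. Writing $H$ for entropy, Pinsker's inequality gives
$$\sum_i\tfrac12\mathbb E\|M_{i+1}-M_i\|_1^2\le\sum_i\mathbb E\,\mathrm{KL}(M_{i+1}\|M_i)=\sum_i\mathbb E\,[H(M_i)-H(M_{i+1})]\le\ln(n+1).$$
When a leg starts at $u$, the conditional law restricted to $V$ is $K_{j-1}(u,\cdot)$. By (1), consecutive leg starts within the piece have $\|M_{i+1}-M_i\|_1>\eta$. So a piece contains at most $1+2\eta^{-2}\ln(n+1)$ leg starts in expectation. The claim follows.

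A *move* from a state $v$ of level $j$ is the $j$-walk from $v$, cut off after $N=\lceil32N_0\rceil$ legs. Let $A(v,u)$ be the probability that the move ends alive at $u$. Let $Z(v,x)$ be the expected number of steps it takes from $x$. The cutoff has probability at most $1/32$, so
$$\|A(v,\cdot)-K_j(v,\cdot)\|_1\le1/16.\tag{2}$$
The strong Markov property gives $G=Z+AG$. Hence, for every $p$,
$$G=\sum_{i<p}A^iZ+A^pG.\tag{3}$$

**Step 3: the remainder is nearly of low rank.** Choose a representative in each large cell. Let $\Pi(v,u)=1$ if $u$ represents the large cell containing $v$, and let all other entries be zero. Thus $\Pi$ has at most $30kJ$ nonzero columns. Put $E=A-\Pi A$.

If $v\notin V_J$, then row $v$ of $E$ has $\ell_1$ norm at most $3/16$, by (2) and Lemma 2. If $v\in V_J$, that row equals $A(v,\cdot)$, and its mass on $V_J$ is at most $\gamma_JT+1/32\le1/16$. Therefore $\|E\|\le1$ and $\|E^2\|\le1/4$.

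Choose an even $p=O(\log(T/\delta))$ with $2^{-p}T\le\delta/4$. Telescoping gives
$$A^pG=E^pG+\sum_{i<p}E^i\,\Pi\,A^{p-i}G.\tag{4}$$
The first term has norm at most $\delta/4$. The sum has rank at most $30kJp$.

The left factors of the sum are the vectors $E^i\mathbf 1_Q$ for large cells $Q$. The right factors are the rows of $A^{p-i}G$ at the representatives. Applying $A$ or $A^\top$ takes $N$ solves in each region, one for each leg, and so takes time $\tilde O(\mu)$. We can therefore compute all factors in time $\tilde O(k\mu)$. Since $\|A\|,\|E\|\le1$ and $\|G\|\le T$, tiny solver errors suffice for total error $\delta/2$.

**Step 4: assembly.** For each $j$ and each distinct set $S=S_j(v)$, recursively build a network for $(1-\gamma_j)P_S$. This chain has lifetime at most $T$, and its Green's function counts visits during a leg. Make a copy $\mathcal N(i,j,l,S)$ of this network for each $0\le i<p$ and $1\le l\le N$.

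Add *junction* nodes $(i,v)$, labelled $v$, for $0\le i\le p$. Take $v^{\rm in}=(0,v)$, and add new output nodes. The remaining arcs are as follows.

1. For $i<p$ and $v$ of level $j$, join $(i,v)$ with weight 1 to input $v$ of $\mathcal N(i,j,1,S_j(v))$.
2. Join output $x$ of $\mathcal N(i,j,l,S)$ to the global output $x^{\rm out}$ with weight $1-\gamma_j$, and to $(i+1,x)$ with weight $\gamma_j$.
3. From that same node, for each $y\notin S$ with $P(x,y)>0$, add an arc of weight $(1-\gamma_j)P(x,y)$. If $y\in V_j$ and $l<N$, it goes to input $y$ of $\mathcal N(i,j,l+1,S_j(y))$. Otherwise it goes to $(i+1,y)$.
4. Add one block, with weights $A^pG$, from the global inputs to the global outputs.

Rules 1–3 describe $p$ successive moves and contribute $\sum_{i<p}A^iZ$. So (3) gives (N1), and Step 3 gives (N3).

For (N2), nodes in the same copy are covered by induction. Suppose $a,b$ are not in the same copy. If $a$ lies in a copy, replace it by that copy's input with the same label. If $b$ lies in a copy, replace it by that copy's output with the same label. By (N1) and (N2) for the copies, this cannot decrease $W^*(a,b)$.

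Now start the process of moves and legs at $a$. Then $W^*(a,b)$ is either the probability of reaching a junction labelled $\bar b$, or the expected size of a subset of the visits to $\bar b$. Both are at most $G(\bar a,\bar b)$. The case where $a$ is a global output is trivial.

**Step 5: cost.** Each level of recursion multiplies total size and depth by $\operatorname{poly}(J,p,N)=\operatorname{polylog}m$. There are $O(\log m/\log k)$ levels. The overhead is therefore
$$k\,(\log m)^{O(\log m/\log k)}=O^*(1).\qquad∎$$

Since $m$ is large, we may assume that all networks below have size at most $m^2$.

## 4. Two algorithms on the network

In this section the lifetime is at most a moderate $T$.

Both algorithms use the same device. Given a factorized block $\widetilde W=XY$ on $I\times I'$ and numbers $\phi(b)\ge0$, store partial sums of the vectors $\phi(b)Y(\cdot,b)$ in a balanced binary tree on $I'$. In time $O^*(1)$ we can then evaluate $\sum_b\widetilde W(a,b)\phi(b)$ over any subtree, or change one value $\phi(b)$.

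**Lemma 4 (sampling).** Let $f\ge0$ satisfy $1/2\le Gf\le2$ entrywise. After $O^*(\mu)$ preprocessing, given any $v$, we can sample $x$ with probability proportional to $G(v,x)f(x)$ in time $O^*(1)$, with tiny total variation error.

*Proof.* Compute $\phi(a)=\sum_x\widetilde W^*(a,x^{\rm out})f(x)$ in reverse topological order, multiplying by each block once.

Starting at $v^{\rm in}$, move from $a$ to $b$ with probability $\widetilde W(a,b)\phi(b)/\phi(a)$. To do so, choose a block using precomputed prefix sums, then descend its tree. After $O^*(1)$ arcs we reach $x^{\rm out}$ with probability proportional to $\widetilde W^*(v^{\rm in},x^{\rm out})f(x)$.

By (N2) and (N3), $\|W^*\|\le m^2T$ and $\|\widetilde W-W\|\le m^2\delta$. For sufficiently small $\delta$, the Neumann series gives $\|\widetilde W^*-W^*\|\le2m^6T^2\delta$. Since $f\le Gf\le2$ and $Gf\ge1/2$, the sampling error is tiny. ∎

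The next lemma uses the threshold decay method of [GNY25, FGY25], which determines the largest entries first. The network tells us which entries will become relevant next.

**Lemma 5 (relative error).** For a nonnegative vector $h$ and tiny $\varepsilon\le1/2$, we can compute $h^\top G$ and $Gh$ within a factor $e^{\pm\varepsilon}$ in every entry, in time $O^*(\mu)$.

*Proof.* We treat $x=h^\top G$. The argument uses only nonnegativity, the entrywise bound $G\le T$, Fact 1 and (N1)–(N3), all of which survive transposition. Set
$$\varepsilon'=\frac{\varepsilon}{n},\qquad\theta=\frac{\varepsilon'}{100n^2T^2},\qquad\theta'=\frac{\theta}{m^4T^2},\qquad\delta=\frac{\theta'}{4m^2},$$
and build the network. Let $D$ be its depth.

*Marking.* To *seed* a state $v$, mark $v^{\rm in}$. Process each newly marked node $a$ as follows. For every block $I\times I'$ with $a\in I$, while the total $\widetilde W$-weight from $a$ to unmarked nodes of $I'$ is at least $\theta'$, descend the block's tree toward the child with more unmarked weight and mark the node $b$ found. This node satisfies $\widetilde W(a,b)\ge\theta'/(2m^2)$, and so $W(a,b)\ge\delta$.

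Each node is marked at most once, so all seedings together take time $O^*(\mu)$. Call $u$ *awake* once $u^{\rm out}$ is marked. We have two properties.

* **(M1)** If $v$ has been seeded and $u$ is not awake, then $G(v,u)\le\theta$.
* **(M2)** If $u$ wakes while $v$ is being seeded, then $x(u)\ge(\delta/T)^Dx(v)$.

For (M1), every path from $v^{\rm in}$ to $u^{\rm out}$ uses an arc from a marked node to an unmarked node. There are at most $m^4$ such arcs, each of weight less than $\theta'$. By (N2), the paths through each have total weight at most $T^2\theta'$.

For (M2), splitting walks at their first visit to $a$ gives $x(b)\ge x(a)G(a,b)/G(a,a)$ for all states $a,b$. Apply this to the labels along the marking path. By (N2), consecutive labels have Green's function at least $\delta$.

*Rounds.* Maintain a set $F$ of finished states with values $\tilde x$, initially empty. For $v\notin F$ maintain
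$$h'(v)=h(v)+\sum_{u\in F}\tilde x(u)P(u,v),\qquad\tau=\max_{v\notin F}h'(v).$$
While unfinished states remain and $\tau>0$, perform this round.

1. Seed every unseeded $v\notin F$ with $h'(v)\ge\theta\tau$.
2. Let $S$ be the set of awake unfinished states. Compute $\tilde y\approx (h'_S)^\top G_S$ with additive error $\varepsilon'\tau/50$. Regard $\tilde y$ as zero outside $S$.
3. Finish every $u$ with $\tilde y(u)\ge\tau/4$, setting $\tilde x(u)=\tilde y(u)$.

At the end, output zero for all unfinished states.

*Correctness.* Put $y=h'^\top G_{V\setminus F}$, so initially $y=x$. By (M1), after step 1 each state $z$ that is not awake has $y(z)\le2nT\theta\tau$. Walks through such states therefore contribute at most $2n^2T^2\theta\tau=\varepsilon'\tau/50$ to any entry of $y$. Hence $|\tilde y-y|\le\varepsilon'\tau/25$.

The newly finished values are thus within $e^{\pm\varepsilon'}$ of $y$. Substituting exact values would leave $y$ unchanged on the remaining states. By nonnegativity, our substitution changes it by a factor within $e^{\pm\varepsilon'}$. A state attaining $\tau$ is always finished, so there are at most $n$ rounds. The total error is within $e^{\pm\varepsilon}$.

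*Time.* After a round, each remaining state has $h'\le y\le\tau/2$. So $\tau$ at least halves.

By (M2), a state $u$ that wakes at threshold $\tau$ has $x(u)\ge(\delta/T)^D\theta\tau/2$. If it is unfinished at a later threshold $\tau'$, then $x(u)\le2nT\tau'$. It therefore belongs to $S$ in only $O^*(1)$ rounds. The solves cost $O^*(\mu)$ in total, and heaps maintain $\tau$ and the seeds. ∎

## 5. Removing the lifetime bound

**Lemma 6.** Let $P$ be any transient chain of size $O(m)$, and let $\varepsilon$ be tiny. In time $O^*(m)$ we can find a chain $P'$ on the same states, of size $\tilde O(m)$ and moderate lifetime, such that
$$G'Y=e^{\pm\varepsilon}G\quad\text{entrywise}.$$
Here $Y$ is an explicit product of $O(\log m)$ nonnegative matrices, each with $O(n)$ nonzero entries.

*Proof.* Represent death by an absorbing state $r$. Remove the other self-loops and renormalize to obtain $P_0$. This contributes a diagonal factor to $Y$.

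In round $i$ we have a chain $P_i$, a partition of the states into *atoms*, and a *leader* in each atom. A set $C_i\ni r$ of leaders are called *centers*. We maintain the following for the walk $P_i$.

* **(a)** From every state, the expected time to reach $C_i$ is at most $T_i$.
* **(b)** From every state, with probability at least $2^{-i}$, the walk reaches the leader of its atom no later than it first reaches $C_i$.
* **(c)** From every $c\in C_i\setminus\{r\}$, the next center visited differs from $c$ with probability at least $\alpha_i$.
* **(d)** If $P_i$ has a transition from an atom to a state $y$ outside it, then $P_0$ also has a transition from that atom to $y$.

Initially the atoms are singletons, all states are centers, $T_0=0$ and $\alpha_0=1$. A round has three parts.

*Discard centers.* Put each center other than $r$ in a set $F$ independently with probability $1/2$. For $c\in F$, let $p_c$ be the probability that the next center visited lies outside $F$. One solve estimates all $p_c$ within $\alpha_i/12$. Discard the centers in $F$ whose estimate is at least $\alpha_i/3$, and call the remaining set $C_{i+1}$.

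By (c) and symmetry, given $c\in F$, we have $p_c\ge\alpha_i/2$ with probability at least $1/2$. So each center other than $r$ is discarded with probability at least $1/4$. Each discarded center has $p_c\ge\alpha_i/4$. Thus (a) holds with $T_{i+1}=T_i+4(T_i+1)/\alpha_i$.

*Merge atoms.* Give the new centers distinct names of $\ell=O(\log m)$ bits. Using $\ell$ solves, estimate for each leader the probability that each bit of the first new center hit equals 1, with error at most $1/(12\ell)$.

If all estimates for a leader are within $1/(3\ell)$ of 0 or 1, they spell the name of a center that is hit first with probability at least $1/2$. Merge the leader's atom into that center's atom, with the center as leader. Each new center is assigned to itself. Other atoms stay unchanged. This gives (b) for round $i+1$.

From an old leader not assigned to $c$, the first new center hit differs from $c$ with probability at least $1/(4\ell)$. By the old property (b), from any state outside the new atom of $c$, this probability is at least $\alpha_{i+1}:=2^{-i}/(4\ell)$.

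*Let each center jump out of its atom.* Let $c\in C_{i+1}\setminus\{r\}$ have new atom $B$. Let $z(x)$ be the expected number of visits to $x$ by the walk from $c$, before it returns to $c$ or leaves $B$. Thus $z(c)=1$. The chain on $B\setminus\{c\}$ has lifetime at most $T_{i+1}$, so Lemma 5 computes $z$ with tiny relative error.

For $y\notin B$, put $f(y)=\sum_xz(x)P_i(x,y)$, and let $s=\sum_yf(y)$. Since $r\notin B$ is reachable, $s>0$. Replace row $c$ of $P_i$ by $f/s$. Do this for all such $c$ simultaneously to obtain $P_{i+1}$.

Only rows of new centers change, so (a) and (b) are unaffected. The new row of $c$ is supported outside its atom, which gives (c). Property (d) is preserved, and it shows that the new rows have $O(m)$ entries in total. These conclusions use only the supports of the new rows, which Lemma 5 computes exactly.

Let $Y_i$ be the identity matrix with each row $c$ replaced by $z/s$. With exact $z$, on the states other than $r$ we have
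$$I-P_{i+1}=Y_i(I-P_i).$$
Indeed, $z(I-P_i)$ vanishes on $B\setminus\{c\}$, equals $-f$ outside $B$, and equals $s$ at $c$.

Atoms are disjoint, so $Y_i$ is triangular after reordering and has positive diagonal. Hence $P_{i+1}$ is transient and $G_i=G_{i+1}Y_i$. By Fact 2, this identity holds with tiny relative error for the computed matrices.

After $O(\log m)$ rounds, with high probability only $r$ remains a center. The lifetime is then $2^{O(\log^2m)}$ and the size is $O(m\log m)$. ∎

**Proof of Theorem C.** Apply Lemma 6 and then Lemma 5. Multiplication by nonnegative matrices preserves relative error. For the stationary distribution, kill the chain at any state $r$. For $v\ne r$ we have $\pi(v)/\pi(r)=\sum_{u\ne r}P(r,u)G(u,v)$. ∎

**Proof of Theorem B.** Kill the walk when it leaves $S$. Its last state is $x$ with probability $G(v,x)q(x)$. Apply Lemma 6 and put $f=Yq$. Since $Gq=\mathbf 1$, all entries of $G'f$ lie within $e^{\pm\varepsilon}$.

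Use Lemma 4 to sample $u$ with probability proportional to $G'(v,u)f(u)$. Then pass through the sparse factors of $Y$. In each factor, choose an entry of the current row in proportion to its weight times the precomputed value of the remaining product applied to $q$. This samples $x$ in proportion to $(G'Y)(v,x)q(x)$. Finally, choose a transition from $x$ out of $S$ in proportion to its probability. ∎

## 6. Sampling arborescences

### 6.1 Reduction to an Eulerian graph

We use the standard reduction, as in [AHSS21]. Replace the outgoing edges of the root $r$ by edges to all other vertices. Let $P$ be the resulting irreducible walk and $\pi$ its stationary distribution. Reverse each edge $(u,v)$ and give it weight $\pi(u)P(u,v)$.

These weights $w$ are Eulerian, and all arborescence weights have been multiplied by the same constant. By Fact 3, it suffices to find the first-entrance edges of a walk from $r$ in this graph. Redefine $m$ as its number of edges.

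Let $\Lambda=m^C$ for a sufficiently large constant $C$. Theorem C supplies weights $\tilde w=e^{\pm\Lambda^{-2}}w$. The analysis concerns the walk with the exact weights $w$.

### 6.2 Directed resistance

Consider any connected Eulerian graph, with weighted degrees $d_v$ and Laplacian $(Lf)(a)=\sum_{e=(a,b)}w_e(f(a)-f(b))$. The Eulerian condition gives
$$g^\top Lf=\sum_{e=(a,b)}w_e\,(g(b)-g(a))\,f(b).\tag{5}$$

For a nonempty set $B$, let $\Gamma_B(v,x)$ be the expected number of visits to $x$ before the walk from $v$ hits $B$, divided by $d_x$. This is the inverse of $L$ restricted to $V\setminus B$, extended by zero. Reversing the graph transposes it.

Define $R(u,v)=\Gamma_{\{v\}}(u,u)$. Let $\hat R$ be effective resistance in the undirected graph that gives each edge conductance $w_e/2$.

**Lemma 7** (standard properties).

1. If $Lf=\mathbf 1_u-\mathbf 1_v$, then $R(u,v)=\frac12\sum_{e=(a,b)}w_e(f(a)-f(b))^2$. In particular, $R$ is symmetric. Also $R\le\hat R$.
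2. For $u\ne v$, the walk from $u$ hits $v$ before returning with probability $1/(d_uR(u,v))$. An edge $e$ between them satisfies $w_eR(u,v)\le1$. If the edges leaving a set containing $u$ but not $v$ have total weight $\omega$, then $R(u,v)\ge1/\omega$.
3. $\Gamma_B(v,x)\le\min\{\Gamma_B(v,v),\Gamma_B(x,x)\}$. The function $\Gamma_B$ is 1-Lipschitz with respect to $R$ in each argument, and $R$ is a metric.

*Proof.* (1) Up to a constant, $f=\Gamma_{\{v\}}(\cdot,u)$. Thus $R(u,v)=f(u)-f(v)=f^\top Lf$, which is the stated energy. Dirichlet's principle says that this energy is at least $R(u,v)^2/\hat R(u,v)$.

(2) The number of visits to $u$ before hitting $v$ is geometric. This gives the first two statements. For the third, the probabilities of first leaving the set by each edge $e$ sum to one, and each is at most $w_eR(u,v)$ by the first inequality of (3).

(3) The bound by $\Gamma_B(x,x)$ follows from the strong Markov property, and the other bound follows by reversal. Splitting the walk when it hits $b$ gives
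$$\Gamma_B(a,x)\le\Gamma_{\{b\}}(a,x)+\Gamma_B(b,x)\le R(a,b)+\Gamma_B(b,x).$$
Reversal handles the second argument. Taking $B=\{c\}$ and $x=a$ gives the triangle inequality. ∎

For disjoint sets $A,B$, define
$$\operatorname{cap}(A,B)=\sum_{a\in A}d_a\Pr\nolimits_a[\text{the next visit to }A\cup B\text{ is in }B].$$
The next lemma is a directed analogue of the conductance bounds used in [Sch18].

**Lemma 8.** Suppose $R(a,b)\ge\sigma$ for all $a\in A$ and $b\in B$. If $A\cup B$ is covered by $\nu$ sets of $R$-diameter at most $\sigma/(4n^4)$, then $\operatorname{cap}(A,B)\le2\nu/\sigma$.

*Proof.* Watch the walk only on $A\cup B$. This gives an Eulerian graph with the same degrees and the same $R$. Its total weight from $A$ to $B$, and from $B$ to $A$, is $\operatorname{cap}(A,B)$. Work in this graph.

Let $\omega$ be the largest bottleneck weight of a path between $u$ and $v$, ignoring directions. Then $\hat R(u,v)\le2n/\omega$, while Lemma 7(2) gives $R(u,v)\ge1/(n^2\omega)$. So $\hat R\le2n^3R$.

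In the undirected graph, identify the vertices of each covering set, one pair at a time. Identifying a pair at resistance $t$ lowers any resistance by at most $t$: the rank-one update formula gives a decrease of $s^2/t$, where the transfer voltage $s$ satisfies $|s|\le t$. The total decrease is at most $\sigma/2$.

All edges between $A$ and $B$ therefore still have effective resistance at least $\sigma/2$. Their total conductance is $\operatorname{cap}(A,B)$. By Foster's theorem, conductance times effective resistance sums to less than $\nu$ over all edges. ∎

### 6.3 A small graph for each scale

Let $\rho$ be a power of two. At scale $\rho$, call an edge *heavy* if $\rho\tilde w_e>\Lambda$, *light* if $\rho\tilde w_e<1/\Lambda$, and *medium* otherwise.

A *class* is a connected component of the heavy edges, ignoring directions. It has $R$-diameter at most $2n\rho/\Lambda$. Write $[v]$ for the class of $v$. A class, and each of its vertices, is *active* if a medium edge joins it to another class.

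The graph $H_\rho$ has the active classes and one extra vertex $*$. It contains the medium edges between distinct classes, with weights $\tilde w$. Join each class to $*$ in both directions with weight $1/(\rho\Lambda)$, then increase one of these two weights to balance the class.

Since $w$ is Eulerian, the imbalance comes only from light edges and from the error in $\tilde w$. It is $O(m/(\rho\Lambda))$ per class. The graph $H_\rho$ is Eulerian, and its hitting times to $*$ are $O(m\Lambda^2)$.

Let $\mu_\rho$ be the size of $H_\rho$, omitting scales with no active class. Each edge is medium at $O(\log m)$ scales, so
$$\sum_\rho\mu_\rho=O(m\log m).\tag{6}$$
One pass through the edges in decreasing weight order builds all these graphs in time $\tilde O(m)$. Primes will denote quantities in $H_\rho$.

**Lemma 9.** Rescale so that $\rho=1$. Let $B$ be a nonempty union of classes. Let $B'$ consist of its active classes, possibly together with $*$, and assume $B'\neq\emptyset$. For active $v,x\notin B$,
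$$\big|\Gamma_B(v,x)-\Gamma'_{B'}([v],[x])\big|\le O(m^2/\Lambda)\,\big(1+\Gamma_B(x,x)\big)\big(1+\Gamma'_{B'}([v],[v])\big).$$

*Proof.* Put $f=\Gamma_B(\cdot,x)$ and $g'=\Gamma'_{B'}([v],\cdot)$. Lift $g'$ to a function $g$ on $V$ that is zero on inactive classes. Define $f'$ by evaluating $f$ at one vertex of each active class, choosing $v$ in $[v]$, and put $f'(*)=0$. Then
$$g^\top Lf=\Gamma'_{B'}([v],[x]),\qquad g'^\top L'f'=\Gamma_B(v,x).$$

Compare these using (5). Edges within a class contribute zero. On a medium edge $(a,b)$ between classes, Lemma 7 in $H_\rho$ gives $\tilde w_e|g(b)-g(a)|\le1$. Also $|f(b)-f'([b])|\le2n/\Lambda$. So its two contributions differ by at most $2n/\Lambda+2\Lambda^{-2}\|f\|_\infty$.

Light edges and edges at $*$ have total weight $O(m^2/\Lambda)$. Each contributes at most its weight times $\|f\|_\infty\|g'\|_\infty$. Lemma 7(3) bounds these two norms. ∎

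Take $B=[u]$, $B'=\{[u]\}$ and $x=v$. Since $0\le R(v,u)-\Gamma_{[u]}(v,v)\le2n\rho/\Lambda$, Lemma 9 shows that for active $u,v$,
$$\min\{R(u,v),R'([u],[v])\}\le\rho\ \Longrightarrow\ |R(u,v)-R'([u],[v])|=O(m^2\rho/\Lambda).\tag{7}$$

**Regions.** By Lemma 7(1), $R'$ is a squared Euclidean distance. As in [SS08, CKP+16], a random projection and $O(\log m)$ solves in $H_\rho$ give points whose squared distances are within a factor 2 of $R'$.

Group together classes connected by edges with $\rho\tilde w_e>\sqrt\Lambda$, and give each group the point of one member. This moves each point by at most $(2n\rho/\sqrt\Lambda)^{1/2}$. Apply Lemma 1 with $\Delta=\sqrt\rho/2$, using volumes in $H_\rho$.

For active $v$, let $S_\rho(v)$ be the union of the classes in the region of its cell. By (7) and the grouping:

* **(S1)** $S_\rho(v)$ has $R$-diameter at most $\rho$;
* **(S2)** each active $x\notin S_\rho(v)$ has $R(v,x)\ge\rho/(10\beta^2)$;
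* **(S3)** each edge leaving $S_\rho(v)$ has $\rho\tilde w_e\le\sqrt\Lambda$.

For each region, build an exit sampler for the walk in $H_\rho$, using Lemma 4 with $f=q$. By (6), the total preprocessing time is $O^*(m)$.

### 6.4 The algorithm

Maintain the visited set $U$ and the current vertex $v$, starting at $r$. Until $U=V$, perform the following *jump*.

1. Let $\omega$ be the largest bottleneck $\tilde w$-weight of a path from $v$ to an unvisited vertex, ignoring directions.
2. Among the powers of two in $[1/(8m\omega),\,4n/\omega]$, choose the largest $\rho$ with $S_\rho(v)\subseteq U$.
3. Sample the edge by which the walk in $H_\rho$ from $[v]$ leaves this region. Abort if it leads to $*$. Otherwise move to its head in the original graph. If that vertex is new, record the edge and add the vertex to $U$.

Also abort after $m^{\kappa+3}$ jumps. On aborting, output any arborescence.

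**The choice of scale is valid.** At every candidate scale, heavy edges have weight greater than $\omega$, so $[v]\subseteq U$. The bottleneck path has no light edge, so $v$ is active.

Lemma 7(2) gives
$$\frac1{2m\omega}\le R(v,V\setminus U)\le\frac{2n}{\omega}.$$
By (S1), the smallest candidate has its region inside $U$. Moreover, the chosen scale satisfies
$$R(v,V\setminus U)\le2\rho.\tag{8}$$
Indeed, either $\rho$ is the largest candidate, or $S_{2\rho}(v)$ contains an unvisited vertex.

**A jump takes amortized time $O^*(1)$.** Use the merge tree of Kruskal's algorithm in decreasing weight order. Every class is a node of this tree. Flag a node when all its vertices have been visited. Then $\omega$ is the merge weight of the lowest unflagged ancestor of $v$. Binary search over ancestors finds it, and also finds $[v]$ at any scale. Each region keeps a count of its unflagged classes. By (6), all updates cost $\tilde O(m)$ in total.

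**A jump is accurate.** Rescale to $\rho=1$. Let $S=S_\rho(v)$, and let $B$ and $B'$ be its complements in the two graphs. The true walk exits by $e=(x,y)$ with probability $\Gamma_B(v,x)w_e$. If $e$ is medium, the corresponding probability in $H_\rho$ is $\Gamma'_{B'}([v],[x])\tilde w_e$.

For $x\in S$, (S1) and (8) give $\Gamma_B(x,x)\le3$. The bottleneck path survives in $H_\rho$, so $\Gamma'_{B'}([v],[v])\le n/\omega\le8mn$. Light edges and edges to $*$ therefore have total exit probability at most $m^{O(1)}/\Lambda$.

For the other edges, apply Lemma 9 and (S3). The two exit distributions are within total variation distance
$$m^{O(1)}\Lambda^{-1/2},\tag{9}$$
where the exponent of $m$ does not depend on $C$.

### 6.5 The number of jumps

Define an *ideal process* by dividing a true random walk into jumps, using rules 1 and 2. Stop it if a jump exits by a light edge. Each region used is already visited, so this process misses no first entrance.

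**Lemma 10.** The ideal process makes $\tilde O(m)$ jumps in expectation.

*Proof.* Fix a scale $\rho$, and count the jumps at this scale that exit by medium edges. By (S2), each joins two active vertices at distance at least $\rho/(10\beta^2)$.

Independently of the walk, partition the active vertices using Fact 4 with this diameter bound. Let $\sigma=\rho/\operatorname{polylog}m$ be the resulting ball radius. Color each part red or blue independently and uniformly. Let $B$ be the blue vertices, and let $A$ be the red vertices whose $\sigma$-ball lies in their part.

Then $R(A,B)\ge\sigma$. Each counted jump starts in $A$ and ends in $B$ with probability at least $1/8$. It is therefore enough to count such jumps for fixed $A,B$.

During each such jump, the walk visits some $a\in A$ from which its next visit to $A\cup B$ is in $B$. At that moment, by (S1) and (8), there is an unvisited vertex within distance $3\rho$ of $a$. Call a visit to $a$ *early* if there is such an unvisited vertex.

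By Lemma 7(2), each excursion from $a$ hits any given other vertex of this ball with probability at least $1/(3\rho d_a)$. A union bound over the ball shows that the expected number of early visits to $a$ is $O(\rho d_a\log m)$.

Whether a visit is early depends only on the past. By the Markov property, the expected number of jumps from $A$ to $B$ is at most
$$O(\rho\log m)\cdot\operatorname{cap}(A,B).$$
The set $A\cup B$ is covered by at most $\mu_\rho$ classes, each of diameter at most $2n\rho/\Lambda\le\sigma/(4n^4)$. By Lemma 8, this bound is $O(\rho\log m\cdot\mu_\rho/\sigma)=\tilde O(\mu_\rho)$. Now sum over scales using (6). ∎

**Proof of Theorem A.** Couple the algorithm with the ideal process, one jump at a time. By (9), we can choose $C$, the sampler accuracy and the preprocessing failure probability so that the following holds except with probability $m^{-\kappa-3}$: the two processes agree for up to $m^{\kappa+3}$ jumps, and neither exits by a light edge or an edge to $*$.

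By Lemma 10 and Markov's inequality, the ideal process reaches the jump limit with probability $o(m^{-\kappa})$. Fact 3 now gives the total variation bound.

The expected number of jumps is $\tilde O(m)$, because failure of the coupling contributes only $O(1)$. The expected time is therefore $O^*(m)$.

For Eulerian tours, fix a first edge, with tail $r$, and sample a uniform arborescence rooted at $r$. At each other vertex, order the outgoing edges uniformly with the tree edge last. At $r$, order them uniformly with the fixed edge first. By the BEST theorem, following these orders is a bijection onto the Eulerian tours. This takes $O(m)$ additional time. ∎
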